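\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ds}{\nabla^{\mathrm{s}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1: (#2)}}

\begin{document}

\title[Non-uniqueness for two-phase fluid flow]{Non-uniqueness in the energy class for the Navier--Stokes equation for two fluids with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

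\begin{abstract}
We study two immiscible viscous fluids of equal density and viscosity, separated by a sharp interface with surface tension. We show that the unforced problem has non-unique global solutions in the Leray--Hopf class, even if one excludes hidden boundaries and requires the energy equality.

In two and three dimensions, a finite union of equal balls at rest is the only solution starting from its data if and only if no two of the balls touch. In two dimensions, uniqueness may also fail for a flat interface and an arbitrarily small $L^2$~velocity, although there is a global solution which is smooth for positive times. For a family of vortices we locate the threshold, which is the time integrability of the Lipschitz norm. The proof is a convex integration scheme whose building blocks are thin films of one fluid inside the other.
\end{abstract}

\maketitle

\section{Introduction}

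\subsection{Context}
For a single viscous fluid, the energy class is quite rigid. In two dimensions, Leray's solutions are unique for all $L^2$~data~\cite{LP}. Convex integration produces many weak solutions~\cite{BV,CL}, but they are not known to lie in the Leray--Hopf class. Non-unique Leray--Hopf solutions in three dimensions were found by other methods, first with a force~\cite{ABC} and recently without~\cite{HWY,HQSZ}.

Much less is known for two fluids with surface tension. Plotnikov~\cite{Pl} (for shear-thickening fluids) and Abels~\cite{Ab} constructed global varifold solutions, in which the surface tension may act on an object larger than the phase boundary. The existence of genuine weak solutions was left open there; see also~\cite{ALNS}. Fischer and Hensel~\cite{FH} proved that varifold solutions obey a weak-strong uniqueness principle. Hensel and Marveggio~\cite{HM} extended it to planar domains with a ninety degree contact angle. In both works, the strong solution has an embedded interface and a Lipschitz velocity.

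This leaves two questions. Does uniqueness actually fail at a change of topology, as suggested in~\cite{FH,HM} by the analogy with mean curvature flow? And can the Lipschitz condition be relaxed to one of Prodi--Serrin type, so that in two dimensions every finite-energy velocity is allowed? We are not aware of an example in the literature of two energy-dissipating solutions of this model with the same data, apart from what can be imported from the one-fluid equation in three dimensions.

We show that the answer to the first question is yes (Theorem~\ref{thm:balls}) and that the answer to the second is no (Theorem~\ref{thm:vortex}). Neither answer is an artifact of varifolds. Our solutions are weak solutions in the usual sense, exist for all times, and satisfy the energy \emph{equality}. The first answer carries over to the contact angle problem (Corollary~\ref{cor:wall}).

We do not settle the existence of such solutions for all data, nor non-uniqueness after a singularity which forms from smooth embedded data. We also do not claim that our solutions describe physical coalescence, for which see~\cite{Ho,ELS}.

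\subsection{PDE formulation of the model}
We work on $\T^d=\R^d/\mathbb{Z}^d$, $d\in\{2,3\}$. Both fluids have density one and viscosity $\mu>0$, and $\sigma>0$ is the surface tension. The first fluid occupies the set $\Omega(t)$ with indicator function $\chi(\cdot,t)$. The equations are
\begin{equation}\label{eq:pde}
\begin{aligned}
\partial_t u+\nabla\cdot(u\otimes u)-\mu\Delta u+\nabla p&=\sigma\bH_{\Omega(t)},\\
\nabla\cdot u=0,\qquad \partial_t\chi+u\cdot\nabla\chi&=0.
\end{aligned}
\end{equation}
Here, the curvature force of a rectifiable hypersurface $\Sigma$ with unit normal $n$ is
\[
\langle\bH_\Sigma,\eta\rangle:=-\int_\Sigma(\Id-n\otimes n):\nabla\eta\dd\mathcal{H}^{d-1},
\]
and $\bH_\Omega$ is the curvature force of the reduced boundary of $\Omega$. If $\Sigma$ is smooth with boundary, $\bH_\Sigma$ is a measure: the mean curvature vector on $\Sigma$ minus the outer conormal on $\partial\Sigma$. With the energy $E(t):=\frac12\|u(t)\|_{L^2}^2+\sigma\Per(\Omega(t))$ and its initial value $E_0$, we define the \emph{surplus}
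\[
S(t):=E_0-E(t)-\mu\int_0^t\|\nabla u\|_{L^2}^2\dd s.
\]
The energy inequality reads $S\geq0$, and the energy equality reads $S=0$.

\subsection{Convex integration with thin films}
Consider a flow which solves the transport equation exactly, and the momentum equation up to the \emph{residual}
\[
F:=\partial_t u+\nabla\cdot(u\otimes u)-\mu\Delta u-\sigma\bH_{\Omega(t)}.
\]
Convex integration usually cancels $F$ by the Reynolds stress of fast oscillations, which makes the dissipation large. We cancel it by surface tension instead. We pinch a tiny droplet off the interface, carry it to the desired place, and spread it into a thin disc. Only a point and then the rim of the disc have to be moved. Both have zero $H^1$~capacity, so this can be done in arbitrarily short time with arbitrarily small dissipation. If such films are created and removed in quick succession, inertia averages their forces, and the average can be made to match~$F$.

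The area of the films is paid for by the surplus. We therefore need $S\geq2\|F\|_*$, where $\|\cdot\|_*$ is dual to the sup norm of the strain~$\Ds u$. Since
\[
S'=-\langle F,u\rangle\leq\tfrac12\|\Ds u\|_{L^\infty}S,\qquad S(0)=0,
\]
a surplus can arise only if the strain is not integrable in time. This is weak-strong uniqueness seen from the other side. We show that a surplus does arise when a hole opens in the gap between two touching drops, and in the core of a borderline vortex. Once there is any surplus, a small part of it pays for a stress which keeps the strain integrable. This lets us continue the flow for all times.

Several ideas are borrowed. The passage through strict subsolutions follows De~Lellis and Sz\'ekelyhidi~\cite{DS,Sz}. Averaging by inertia is a version of the temporal corrector in~\cite{CL}. Cheap transport of sets of small capacity is familiar from geodesic distances on diffeomorphism groups~\cite{JM}. Stuvard and Tonegawa~\cite{ST} open a hole at a flat singular point of a minimal surface to obtain a nontrivial Brakke flow. For the Euler equations, the sharpness of the Lipschitz condition is studied in~\cite{CZZ,Conv}. The uniqueness halves of our theorems are a simple case of the relative entropy method of~\cite{FH}.

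\section{Main results}

\subsection{Uniqueness and non-uniqueness of evolutions}
BV~solutions are the varifold solutions of~\cite{HM} whose varifold is just the phase boundary; see Definition~\ref{def:BV}. They are defined for all $t\geq0$.

\begin{theorem}\label{thm:balls}
Let $d\in\{2,3\}$. Let $\Omega_0\subset\T^d$ be a finite union of pairwise disjoint open balls of the same radius $R\leq\frac18$, and let $u_0=0$.
\begin{itemize}
\item[i)] If no two balls touch, the static solution is the only BV~solution.
\item[ii)] If two balls touch at a point $x_0$, there are uncountably many BV~solutions with energy equality. For every $V>0$, one of them satisfies
\begin{equation}\label{eq:neck}
|B_{Vt}(x_0)\setminus\Omega(t)|\leq e^{-1/t}\quad\text{for all small }t>0.
\end{equation}
\end{itemize}
\end{theorem}

In $\R^d$, finite unions of equal balls are exactly the critical points of the perimeter at fixed volume~\cite{DM}. Our second result concerns a perfectly regular interface.

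\begin{theorem}\label{thm:vortex}
Let $d=2$ and $\Omega_0=\{0<x_2<\frac12\}$. Let $A>0$ and $\beta>\frac12$, and let $\zeta_0\in C_c^\infty(B_{1/16};[0,1])$ be radial and equal to one near the origin. Set
\[
U(x):=\frac{A\,\zeta_0(x)\,x^\perp}{|x|^2\log^\beta(1/|x|)},\qquad
u_0(x):=U(x-\tfrac14e_2)-U(x+\tfrac14e_2).
\]
Let $v$ be the Leray solution of the one-fluid Navier--Stokes equation with datum $u_0\in L^2(\T^2)$. Then $v$ is smooth for $t>0$,
\begin{equation}\label{eq:lip}
\|\nabla v(t)\|_{L^\infty}\leq\frac{C}{t\log^\beta(1/t)}\quad\text{for all small }t>0,
\end{equation}
and $(\chi_0,v)$ is a BV~solution with energy equality.
\begin{itemize}
\item[i)] If $\beta>1$, it is the only BV~solution.
\item[ii)] If $\beta<1$, or if $\beta=1$ and $A\geq A_0(\mu)$, there are uncountably many other BV~solutions with energy equality.
\end{itemize}
\end{theorem}

Shrinking the support of $\zeta_0$ makes $\|u_0\|_{L^2}$ arbitrarily small. The field $v$ lies in the Prodi--Serrin class $L^4_{t,x}$. For $\sigma=0$ the velocity would be unique, so it is the surface tension which destroys uniqueness.

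\begin{corollary}\label{cor:wall}
Consider the channel $\T^{d-1}\times(0,\frac12)$ with complete slip and ninety degree contact angle. That is, as in~\cite{HM}, the velocity and the test fields are tangent to the walls, and only the interface inside the channel is counted. Then the drop $B_R(Re_d)$, $R\leq\frac18$, at rest and touching a wall, is the initial datum of uncountably many BV~solutions with energy equality.
\end{corollary}

The non-uniqueness statements are proved in two parts, described in the next two subsections.

\subsection{From short-time subsolutions to global solutions}
Let $\Ds\eta$ be the symmetric gradient, measured in the operator norm. For a vector-valued distribution $F$ put
\[
\|F\|_*:=\sup\big\{\langle F,\eta\rangle:\eta\in C^\infty(\T^d;\R^d),\ \nabla\cdot\eta=0,\ |\Ds\eta|\leq1\big\}.
\]
This seminorm vanishes on gradients, and it is finite only if $F$ has mean zero.

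\begin{definition}[Regular sets and flows]
An open set $\Omega\subset\T^d$ with $0<|\Omega|<1$ is \emph{regular} if $\partial\Omega$ is a finite union of compact smooth hypersurfaces, possibly with boundary, and if all points of $\partial\Omega$ outside a closed $\mathcal{H}^{d-1}$-null set are good. A point is \emph{good} if it lies on exactly one of the hypersurfaces, in its interior, and $\Omega$ is locally one side of that hypersurface.

A \emph{regular flow} on a time interval is a solenoidal field $u$, smooth in $(x,t)$ and with constant mean, together with regular sets $\Omega(t)$ transported by $u$.
\end{definition}

\begin{definition}[Subsolution]\label{def:sub}
A pair $(\chi,u)\in C([0,T);L^1\times L^2)$ with initial value $(\chi_0,u_0)$ of finite energy is a \emph{subsolution} on $[0,T)$ if the following holds.
\begin{itemize}
\item There is a closed countable set $\cN\subset[0,T)$, containing $0$, such that the pair is a regular flow on each component of $[0,T)\setminus\cN$.
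\item There is a continuous nondecreasing \emph{margin} $\omega\colon(0,T)\to(0,\infty)$ with
\[
S(t)\geq2\|F(t)\|_*+\omega(t)\quad\text{for all }t\notin\cN.
\]
\end{itemize}
\end{definition}

\begin{proposition}[Conditional existence]\label{prop:cond}
Let $(\bar\chi,\bar u)$ be a subsolution on $[0,T)$. Let $T'<T$, and let $\eps\colon(0,\infty)\to(0,\infty)$ be continuous. Then there is a BV~solution $(\chi,u)\in C([0,\infty);L^1\times L^2)$ with the same data and with energy equality such that
\[
\|\chi(t)-\bar\chi(t)\|_{L^1}+\|u(t)-\bar u(t)\|_{L^2}\leq\eps(t)\quad\text{for }0<t\leq T'.
\]
\end{proposition}

The proof is given in Subsection~\ref{sec:cond}. It rests on the next two results, which are proved in Sections~\ref{sec:films} and~\ref{sec:cont}.

\begin{proposition}[Trading the residual for area]\label{prop:step}
Let $(\chi,u)$ be a regular flow near a time $t_0$. Let $a>0$ with $a\geq2\|F(t_0)\|_*$, and let $\eps>0$. Then there is $\tau_0>0$ with the following property. On every compact interval $I\subset(t_0-\tau_0,t_0+\tau_0)$ there is a pair $(\tilde\chi,\tilde u)\in C(I;L^1\times L^2)$ which equals $(\chi,u)$ at both ends of $I$ and which, except at finitely many times, is a regular flow satisfying
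\[
\|\tilde F\|_*+\|\tilde u-u\|_{H^1}+\|\tilde\chi-\chi\|_{L^1}\leq\eps,\qquad \tilde E\leq E+a+\eps.
\]
Moreover, $\tilde E\geq E+a-\eps$ outside a set of measure $\eps|I|$.
\end{proposition}

\begin{proposition}[Continuation]\label{prop:cont}
For every subsolution on $[0,T)$ and every $T'<T$, there is a subsolution on $[0,\infty)$ which agrees with it on $[0,T']$.
\end{proposition}

\subsection{Existence of subsolutions}
It remains to generate a surplus from the initial data. This is done in Sections~\ref{sec:neck} and~\ref{sec:vortex}.

\begin{proposition}\label{prop:neck}
For the data of Theorem~\ref{thm:balls}~ii) and every large $V$, there is a subsolution on a short time interval with $B_{Vt/2}(x_0)\subset\Omega(t)$.
\end{proposition}

\begin{proposition}\label{prop:vortex}
For the data of Theorem~\ref{thm:vortex}~ii) and every small $\lambda>0$, there is a subsolution $(\chi_0,u_\lambda)$ on a short time interval. For some $c>0$ and small $t$, it holds that $\|u_\lambda(t)-u_{\lambda'}(t)\|_{L^2}=c|\lambda-\lambda'|\log^{-\beta}(1/t)$.
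\end{proposition}

\subsection{Definition of BV solutions}
\begin{definition}\label{def:BV}
A \emph{BV~solution} of~\eqref{eq:pde} with data $(\chi_0,u_0)$ consists of a function $\chi\in L^\infty(0,\infty;BV(\T^d;\{0,1\}))$ and a solenoidal field $u\in L^\infty(0,\infty;L^2)$ with $\nabla u\in L^2_{t,x}$, such that $S(t)\geq0$ for almost every $t$ and
\begin{align*}
\int_0^\infty\!\!\int\chi(\partial_t\varphi+u\cdot\nabla\varphi)\dd x\dd t&=-\int\chi_0\varphi(0)\dd x,\\
\int_0^\infty\!\Big(\int u\cdot\partial_t\eta+(u\otimes u-\mu\nabla u):\nabla\eta\dd x+\sigma\langle\bH_{\Omega(t)},\eta\rangle\Big)\dd t&=-\int u_0\cdot\eta(0)\dd x
\end{align*}
for all $\varphi,\eta\in C_c^\infty(\T^d\times[0,\infty))$ with $\nabla\cdot\eta=0$. It has \emph{energy equality} if $S(t)=0$ for almost every $t$.
\end{definition}

\subsection{Notation}
We write $x=(x',x_d)$ and $D_r:=\{|x'|\leq r,\ x_d=0\}$. The symbol $|\cdot|$ also denotes the volume of a set, the area of a hypersurface and the total variation of a measure. The Leray projection is $\mathbb{P}$. For a diffeomorphism $X$ we put $X_*w:=(\nabla X\,w)\circ X^{-1}$. If $\Omega(t)$ is transported by $w$ and $X_t$ is the flow of $u$, then $X_t\Omega(t)$ is transported by $u+(X_t)_*w$.

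We fix a smooth radial function $m\colon\R^d\to[0,1]$ which equals one on $B_1$ and is positive exactly on $B_2$. The Fourier multiplier $m(k/N)$, $k\in\mathbb{Z}^d$, is denoted by $M_N$.

\section{Proof of main results}

\subsection{Properties of the seminorm}
By definition, $\|\bH_\Sigma\|_*\leq|\Sigma|$, and $\|\nabla\cdot G\|_*\leq C\|G\|_{L^1}$ for symmetric tensor fields $G$. We also need the following facts.

\begin{lemma}\label{lem:norm}
\begin{itemize}
\item[i)] Let $\eta$ be a test field for $\|\cdot\|_*$. Then $[\eta]_{C^{1/2}(\T^d)}\leq C$. For $r\in(0,1)$, one can subtract an infinitesimal rigid motion from the periodic extension of $\eta$ so that the result $\bar\eta$ satisfies
\[
[\bar\eta]_{C^{1/2}(B_{4r})}\leq Cr^{1/2},\qquad|\bar\eta(x)|\leq Cr^{-1/2}(r+|x|)^{3/2}\quad\text{on }\R^d.
\]
\item[ii)] For measures with mean zero, $\|F\|_*\leq C|F|$. A bounded sequence of such measures which converges weakly-$*$ also converges in $\|\cdot\|_*$.
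\item[iii)] It holds that $\|M_NF\|_*\leq C\|F\|_*$, $\|F-M_NF\|_*\leq C|F|/N$ and $\|F-e^{\delta^2\Delta}F\|_*\leq C\delta|F|$.
\end{itemize}
\end{lemma}

\begin{proof}
Korn's inequality in $L^{2d}$ and Morrey's embedding give the H\"older bounds. They also give rigid motions $A_j$ with $|\eta-A_j|\leq C2^jr$ on $B_{2^jr}$. Comparing consecutive $A_j$ yields $|\eta-A_2|\leq Cj2^jr$ on $B_{2^jr}$ for $j\geq2$. This proves~i), and ii) follows by the Arzel\`a--Ascoli theorem. For iii), move the multiplier to $\eta$ and use $\Delta\eta=2\nabla\cdot\Ds\eta$. The kernels of $M_N$, $(1-M_N)\Delta^{-1}\nabla$ and $(1-e^{\delta^2\Delta})\Delta^{-1}\nabla$ have $L^1$~norms at most $C$, $C/N$ and $C\delta$.
\end{proof}

By ii), for a regular set $\Omega$ the map $X\mapsto\bH_{X\Omega}$ is continuous from $C^2$~diffeomorphisms to $\|\cdot\|_*$. In particular, $F$ is continuous in time along a regular flow.

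\subsection{Conditional existence: Proof of Proposition~\ref{prop:cond}}\label{sec:cond}
By Proposition~\ref{prop:cont}, we may assume $T=\infty$.

\step{1}{One iteration}
Let $(\chi,u)$ be a subsolution on $[0,\infty)$, let $n\in\mathbb{N}$, and let $\eps(t)>0$ be continuous. We claim that there is a subsolution $(\tilde\chi,\tilde u)$ with the same data such that, at its regular times,
\begin{equation}\label{eq:iter}
\|\tilde u-u\|_{H^1}+\|\tilde\chi-\chi\|_{L^1}\leq\eps(t),\qquad\|\tilde F\|_*\leq\frac1n,\qquad\int_0^\infty e^{-t}\tilde S\dd t\leq\frac{1+E_0}{n}.
\end{equation}
Decrease the margin so that $\omega\leq1/n$. For $t_0\notin\cN$, apply Proposition~\ref{prop:step} with $a=S(t_0)-\omega(t_0)/2$ and a tolerance $\eps_0$. Take $\eps_0$ and then $\tau_0\leq\frac12$ so small that, for $|t-t_0|<\tau_0$, both $S$ and $\omega$ vary by at most $\eps_0$ and
\[
\eps_0\leq\min\Big\{\eps(t),\dist(t,\cN),\frac{\omega(t)}{100}\Big\},\qquad
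\mu\eps_0\big(2\|\nabla u(t)\|_{L^2}+\eps_0\big)\leq\frac{e^{-t}\omega(t)}{10}.
\]
Divide each component of $(0,\infty)\setminus\cN$ into a locally finite family of compact intervals, each contained in one of these neighborhoods, and perturb on all of them. The new exceptional set is closed and countable. The new pair is continuous at $\cN$ because $\eps_0\leq\dist(t,\cN)$.

Since $\omega$ is nondecreasing, the dissipation up to time $t$ changes by at most $\omega(t)/10$. Hence
\[
\tilde S(t)\geq S(t)-a-\eps_0-\frac{\omega(t)}{10}\geq\frac{\omega(t)}3\geq2\|\tilde F(t)\|_*+\frac{\omega(t)}4.
\]
In the same way, $\tilde S\leq\omega$ outside a fraction $\eps_0$ of each interval. As $\tilde S\leq E_0$ everywhere, the claim follows.

\step{2}{Passage to the limit}
Iterate Step~1 to obtain subsolutions $(\chi_n,u_n)$, using tolerances $\delta_n\min\{\eps(t),e^{-t}\}$ with $\sum\delta_n\leq1$. They converge to a pair $(\chi,u)$ in $C([0,\infty);L^1\times L^2)$, and $\nabla u_n\to\nabla u$ in $L^2_{t,x}$.

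The functional $J(\chi):=\int_0^\infty e^{-t}\Per(\Omega(t))\dd t$ is lower semicontinuous for this convergence. Once $\chi_n$ is constructed, we may therefore take all later tolerances so small that $J(\chi)\geq J(\chi_n)-1/n$. Then $J(\chi_n)\to J(\chi)$. Reshetnyak's continuity theorem \cite[Theorem~2.39]{AFP}, applied to the measures $e^{-t}\nabla\chi_n\dd t$, gives $\bH_{\Omega_n(t)}\to\bH_{\Omega(t)}$ in space-time distributions.

Each subsolution satisfies the identities of Definition~\ref{def:BV} with the additional force $F_n$. Indeed, a continuous function with bounded derivative outside a closed countable set is Lipschitz. By~\eqref{eq:iter}, the limit satisfies them exactly. Finally, $S\geq0$ almost everywhere by lower semicontinuity, and $\int e^{-t}S\dd t=\lim\int e^{-t}S_n\dd t=0$. \qed

\subsection{A uniqueness criterion}
\begin{lemma}\label{lem:unique}
Assume either that $\Omega_0$ is as in Theorem~\ref{thm:balls}~i) and $v=0$, or that $\Omega_0$ is the strip of Theorem~\ref{thm:vortex} and $v$ is a one-fluid Leray solution tangent to $\partial\Omega_0$. If $\Lambda(t):=\|\nabla v\|_{L^\infty}+t\|v\|_{C^3}$ belongs to $L^1_{\mathrm{loc}}[0,\infty)$, then $(\chi_0,v)$ is the only BV~solution with its data.
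\end{lemma}

\begin{proof}
Let $(\chi,u)$ be a BV~solution with inner normal $n$, and put $w:=u-v$. Let $\xi$ be a smooth extension of the inner normal of $\Omega_0$ with $|\xi|\leq1$, locally constant near $\partial\Omega_0$ in the flat case. Let $\vartheta$ be a smooth truncation of the signed distance to $\partial\Omega_0$, negative in $\Omega_0$. Define the nonnegative quantities
\[
e(t):=\tfrac12\|w\|_{L^2}^2+\mu\int_0^t\|\nabla w\|_{L^2}^2\dd s+\sigma\int(1-n\cdot\xi)\dd|\nabla\chi|,\qquad
q(t):=\int(\chi-\chi_0)\vartheta\dd x.
\]
Volume is conserved and $\nabla\cdot\xi$ is constant on $\partial\Omega_0$, so $|\int(\chi-\chi_0)\nabla\cdot\xi\dd x|\leq Cq$. Combine the energy inequality for $u$, the energy equality for $v$, and the momentum equation tested with $v$. For almost every $t$, this gives
\[
e(t)\leq Cq(t)+\int_0^t\|\nabla v\|_{L^\infty}\|w\|_{L^2}^2+\sigma|\langle\bH_{\Omega(s)},v\rangle|\dd s.
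\]
In the flat case put $b:=2\Ds v\,\xi-(\xi\cdot\Ds v\,\xi)\xi$. Then
\[
n\cdot\Ds v\,n=(n-\xi)\cdot\Ds v\,(n-\xi)-(1-n\cdot\xi)\,\xi\cdot\Ds v\,\xi+n\cdot b.
\]
On $\partial\Omega_0$ we have $\nabla\cdot b=\pm\partial_1^2v_2=0$, and $\xi\cdot b=-\partial_1v_1$ has integral zero. Integrating the last term by parts, we obtain
\[
|\langle\bH_\Omega,v\rangle|\leq C\|\nabla v\|_{L^\infty}e+C\|v\|_{C^3}q.
\]
The transport equation gives $q'=\int(\chi-\chi_0)u\cdot\nabla\vartheta\dd x$, where $|v\cdot\nabla\vartheta|\leq C\Lambda|\vartheta|$. On each short normal segment through $\partial\Omega_0$, the square of $\int|\chi-\chi_0|$ is at most $C\int|\chi-\chi_0||\vartheta|$, and $\sup|w|$ is controlled by the one-dimensional $H^1$~norm. Hence $q'\leq C\Lambda q+Cq^{1/2}\|w\|_{H^1}$.

With $\bar e(t):=\operatorname{ess\,sup}_{s\leq t}e(s)$, we get $q(t)\leq Ct\bar e(t)$ for $t\leq1$, and so $\bar e(t)\leq C(t+\int_0^t\Lambda)\bar e(t)$. Thus $e=q=0$ for small times. The argument restarts at any time up to which the two solutions agree.
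\end{proof}

\subsection{Proof of Theorem~\ref{thm:balls}}
Part i) is Lemma~\ref{lem:unique}. Propositions~\ref{prop:neck} and~\ref{prop:cond} give a solution with~\eqref{eq:neck}. Since $|B_{Vt}(x_0)\setminus\Omega_0|\geq c(Vt)^{d+1}$, it differs from the static solution at all small positive times. Letting the balls first rest for an arbitrary time gives uncountably many solutions. \qed

\subsection{Proof of Theorem~\ref{thm:vortex}}
The Leray solution is unique, is smooth for $t>0$, and has energy equality. By uniqueness it inherits the symmetry of $u_0$ under $x_2\mapsto-x_2$. Hence it is tangent to $\partial\Omega_0$. Since $\bH_{\Omega_0}=0$, the pair $(\chi_0,v)$ is a BV~solution.

Write $L=L(t):=\log(1/t)$. We have
\begin{equation}\label{eq:dom}
L^\beta\sqrt t\,|U(\sqrt t\,y)|\leq C|y|^{-1}(1+\log_+|y|)^\beta\in L^1(\R^2)+L^4(\R^2).
\end{equation}
So the heat flow of $u_0$ has size $CL(T)^{-\beta}$ in the norm $\sup_{t\leq T}\sum_{k\leq4}t^{\frac14+\frac k2}\|\nabla^k\cdot\|_{L^4}$. The Duhamel bilinear form is bounded in this norm, uniformly for $T\leq1$: put the derivatives on the semigroup for $s<t/2$ and on the product for $s>t/2$. Kato's fixed point argument~\cite{Ka} then gives the same bound for $v$ when $T$ is small. By interpolation, $\|\nabla^kv(t)\|_{L^\infty}\leq Ct^{-(k+1)/2}L^{-\beta}$ for $k\leq3$.

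This proves~\eqref{eq:lip}, and part i) follows from Lemma~\ref{lem:unique}. Part ii) follows from Propositions~\ref{prop:vortex} and~\ref{prop:cond} with $\eps(t)=t$. \qed

\section{Cancellation of the residual by thin films}\label{sec:films}

A \emph{path} is a family $(\Omega_s,w_s)_{s\in[0,1]}$ which is continuous in $L^1\times L^2$, is a regular flow except at finitely many $s$, and has $w_0=w_1=0$. Its \emph{size} is
\[
\sup_s\big(\|w_s\|_{H^1}+\|\partial_sw_s\|_{L^2}\big).
\]
Paths can be reversed and concatenated. If $W$ is supported in $B_2$ and $r(s)\in(0,1]$, then, because $d\geq2$,
\begin{equation}\label{eq:size}
\text{the size of }\ r'\,W(\cdot/r)\ \text{ is at most }\ C\sup_s\big(|r'|+|r'|^2+|r''|\big)\|W\|_{H^1}.
\end{equation}

\subsection{Construction of local building blocks}
\begin{lemma}[Moving a point and a rim]\label{lem:cap}
Let $\eps\in(0,\frac14)$.
\begin{itemize}
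\item[i)] There are smooth solenoidal fields $W_e$, linear in $e\in\R^d$ and supported in $B_1$, such that $W_e=e$ near the origin and $\|W_e\|_{H^1}\leq\eps|e|$.
\item[ii)] There is a smooth solenoidal field $W$, supported within distance $\eps$ of $\partial D_1$ and with $\|W\|_{H^1}\leq\eps$, which in some slab around $\{x_d=0\}$ has the form
\begin{equation}\label{eq:rim}
W(x)=\Big(\varphi(\alpha)\frac{x'}{\alpha},\,-(d-1)\varphi'(\alpha)x_d\Big),\qquad\alpha=|x'|^{d-1}.
\end{equation}
Here $0\leq\varphi\leq1$, and $\varphi=1$ near $\alpha=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta\colon\R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. Let $\rho$ be a one-homogeneous function which is smooth and positive away from the origin. The cutoff $\phi_L:=\theta(L^{-1}\log(1/\rho))$ satisfies $|\nabla^k\phi_L|\leq CL^{-1}\rho^{-k}$ for $k=1,2$. In dimension two or more, its product with a linear function therefore tends to zero in $H^2$ as $L\to\infty$.

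For i), take $(W_e)_i:=\frac1{d-1}\sum_j\partial_j\big(\phi_L\,(e_ix_j-e_jx_i)\big)$. For ii), use the two variables $(\alpha-1,x_d)$. Choose $\rho$ even in $x_d$ and equal to $|\alpha-1|$ where $2|x_d|\leq|\alpha-1|$. Then $\phi_L$ does not depend on $x_d$ in a thin slab. Put $\psi:=x_d\phi_L$ and $W:=(\partial_{x_d}\psi\,x'/\alpha,\,-(d-1)\partial_\alpha\psi)$.
\end{proof}

\begin{lemma}[Pinching off a droplet]\label{lem:pinch}
Let $p$ be a good point of a regular set $\Omega$, let $\nu$ be either unit normal at $p$, and let $K\geq5$. For small $h>0$ there is a path from $\Omega$ of size $O(h^{d/2})$, supported in $B_{2Kh}(p)$, along which the interface in this ball has area $O(h^{d-1})$. At its end, $\Omega$ has changed only in $B_{3h}(p)$ and in a round ball of radius at most $h$ centered at $p+Kh\nu$. This ball has switched its phase.
\end{lemma}

\begin{proof}
We use the following fact. Let $f$ be a smooth compactly supported function with integral zero on a connected oriented hypersurface. Then $f$ is the normal trace of a smooth compactly supported solenoidal field. Indeed, $f\dd\mathcal{H}^{d-1}$ is the differential of a compactly supported $(d-2)$-form. Extend this form to a thin neighborhood and take the field dual to its differential. The construction depends smoothly on parameters. So every compactly supported isotopy of hypersurfaces which preserves the volume enclosed by each component is generated by such fields.

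\step{1}{The change of topology}
Let $A_-$ and $A_+$ be smooth rotationally symmetric sets which agree with the double cone $\{|x'|<|x_d|\}$ outside $B_1$. In $A_-$ the two halves are joined by a neck, and in $A_+$ they are separated. By adding a dent or a bulge, we arrange that the flux of the field $x$ through each component of $\partial A_\pm$ vanishes. As $x\cdot n=0$ on the cone, there are solenoidal fields $W_\pm$ supported in $B_2$ with $W_\pm\cdot n=x\cdot n$ on $\partial A_\pm$.

For any positive function $r(s)$, the sets $rA_\pm$ are then transported by $r'W_\pm(\cdot/r)$. Let $r$ decrease from $1$ to $0$ using $A_-$, and increase back to $1$ using $A_+$, with $r=(s-\frac12)^2$ near $s=\frac12$. By~\eqref{eq:size}, this path has finite size.

\step{2}{The flat model}
By a volume-preserving isotopy, let a mushroom grow out of a half-space, such that its neck agrees with a translate of $A_-$ in a ball of radius~$3$. Cut the neck by Step~1. Then lift the cap along the axis and deform it, at constant volume, into a round ball. After rescaling, everything takes place in $B_1$.

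\step{3}{The general case}
Take coordinates with $p=0$ and $\nu=e_d$, so that the interface is a graph $x_d=f(x')=O(|x'|^2)$. Cut off a potential of the solenoidal field $-f(x')e_d$ between $B_{2h}$ and $B_{3h}$. The resulting flow flattens the interface in $B_h$. Apply Step~2 at scale $h$, and translate the droplet to $Khe_d$ with a field as in Lemma~\ref{lem:cap}~i). All these fields have the form $hw(\cdot/h)$ with $w$ of bounded size, which gives the estimates.
\end{proof}

\subsection{From droplets to films}
A \emph{disc family} for $\Omega$ is a finite union $\cD$ of pairwise disjoint closed flat $(d-1)$-dimensional discs of radius at most $\frac18$ which do not meet $\partial\Omega$. Fix a smooth nondecreasing function $\varrho$ which is zero on $[0,\frac12]$ and one near~$1$. Let $\cD_s$ be obtained by shrinking each disc about its center by the factor $\varrho(s)$.

\begin{lemma}\label{lem:film}
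Let $\cD$ be a disc family for a regular set $\Omega$, let $\mathcal{K}$ be a $C^2$-compact set of diffeomorphisms, and let $\eps>0$. There is a path from $\Omega$ of size at most $\eps$ such that, for all regular $s$ and all $\Psi\in\mathcal{K}$, we have $|\Omega_s\triangle\Omega|\leq\eps$ and
\[
\|\bH_{\Psi\Omega_s}-\bH_{\Psi\Omega}-2\bH_{\Psi\cD_s}\|_*+\big|\Per(\Psi\Omega_s)-\Per(\Psi\Omega)-2|\Psi\cD_s|\big|\leq\eps.
\]
\end{lemma}

\begin{proof}
Let $x_i$ and $\ell_i$ be the centers and radii of the discs. Steps~1 and~2 below are carried out for one disc after another, on fixed subintervals of $[0,\frac12]$.

\step{1}{Bringing a droplet to $x_i$}
Let $O$ be the component of $\T^d\setminus\partial\Omega$ containing $x_i$. Its boundary has positive area and so contains a good point $p_i$. We take these points distinct. Choose a smooth curve $\gamma\colon[0,1]\to\overline O$ from $p_i$ to $x_i$ which begins as the normal segment $p_i+\lambda\nu$. Choose it so that, for some $c>0$, the distance of $\gamma(\lambda)$ from $\partial\Omega$ and from the other centers is at least $2c\lambda$.

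Lemma~\ref{lem:pinch} creates a droplet at $\gamma(Kh)$. Let $\lambda(s)$ increase from $Kh$ to $1$, and use the velocity
\[
\lambda'\,W_{\gamma'(\lambda)}\Big(\frac{x-\gamma(\lambda)}{c\lambda}\Big).
\]
As in~\eqref{eq:size}, its size is at most $C(\gamma,c)\sup_{|e|=1}\|W_e\|_{H^1}$, uniformly in $K$ and $h$. Fix $W_e$ so that this is small. Then fix $K$ so large that the droplet stays where the field is constant, and that $cK>3$. The droplet is then translated to $x_i$, and no other part of the interface moves.

\step{2}{Flattening the droplet}
Take coordinates in which the disc is $D_{\ell_i}$. Fix a solenoidal field $W_0$, supported in $B_2$ and equal to $(x',-(d-1)x_d)$ on $B_1$. Use the velocity $r'W_0(\cdot/r)$, where $r$ increases from the radius of the droplet to a small number $r_0$. The droplet stays in $\overline{B_r}$ and becomes an ellipsoid with equator $\partial D_{r_0}$, whose thickness tends to zero with $h$. By~\eqref{eq:size}, the size is $O(r_0)$, uniformly in $h$. Up to here, the interface has changed only by pieces of area $O(r_0^{d-1})+O(h^{d-1})$.

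\step{3}{Spreading the film}
For $s\geq\frac12$ use, for all discs at once, the velocity $r'W(\cdot/r)$ with $r=r_0+(\ell_i-r_0)\varrho(s)$ and $W$ from Lemma~\ref{lem:cap}~ii). Choose $W$, independently of $r_0$ and $h$, so that the size is small and the supports stay in disjoint neighborhoods of the discs, away from $\partial\Omega$. By~\eqref{eq:rim}, the flow $\Xi_s$ preserves the plane of the disc and maps $D_{r_0}$ onto $D_{r(s)}$. This disc differs from $D_{\varrho(s)\ell_i}$ by area $O(r_0)$.

Fix $r_0$ small and let $h\to0$. The maps $\Xi_s$ do not depend on $h$. The boundaries of the ellipsoids converge, as unoriented varifolds, to $D_{r_0}$ with multiplicity two. By convexity, their second fundamental forms are bounded in $L^1$. Both properties persist under the compact family of maps $\Psi\circ\Xi_s$. Lemma~\ref{lem:norm}~ii) now gives the claim for small $h$.
\end{proof}

\begin{lemma}[Averages of films]\label{lem:HB}
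Let $\Omega$ be regular, let $F$ be a measure with mean zero, and let $a>0$ with $a\geq2\|F\|_*$. Then $F$ lies in the $\|\cdot\|_*$-closed convex hull of the forces $2\sigma\bH_\cD$, where $\cD$ runs over the disc families with $2\sigma|\cD|=a$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a nonzero $\|\cdot\|_*$-continuous linear functional on the measures with mean zero. By the Hahn--Banach theorem, it suffices to show $\Lambda(F)\leq\sup_\cD\Lambda(2\sigma\bH_\cD)$.

By Lemma~\ref{lem:norm}~ii), $\Lambda$ is integration against the continuous field $\eta_i(x):=\Lambda(e_i(\delta_x-1))$. Since $\Lambda$ vanishes on gradients, $\eta$ is solenoidal. Since $|\Lambda(\nabla\cdot G)|\leq C\|G\|_{L^1}$ for smooth symmetric $G$, its strain is bounded. Mollifying $\eta$ gives $\Lambda(F)\leq\|F\|_*\|\Ds\eta\|_{L^\infty}$.

Let $\lambda<\frac12\|\Ds\eta\|_{L^\infty}$. The largest eigenvalue of a trace-free symmetric matrix of order $d\leq3$ is at least half its norm. So there are a Lebesgue point $x_*\notin\partial\Omega$ and a unit vector $\nu$ with $\nu\cdot\Ds\eta(x_*)\nu>\lambda$. Let $D$ be a disc with center $x_*$, normal $\nu$ and small radius $\ell$, chosen so that $k:=a/(2\sigma|D|)$ is an integer.

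The function $y\mapsto\Lambda(\bH_{D+y\nu})/|D|$ is continuous. Its mean over $|y|<\ell$ is the mean of $\nu\cdot\Ds\eta\,\nu$ over a small cylinder, which exceeds $\lambda$. Hence the function exceeds $\lambda$ on an interval. Taking $k$ distinct values of $y$ in this interval gives a family with $\Lambda(2\sigma\bH_\cD)>a\lambda$. This proves the required inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}
Write $\Omega:=\Omega(t_0)$.

\step{1}{A schedule of films}
By Lemma~\ref{lem:HB}, $F(t_0)$ is within $\eps/8$ of a finite convex combination $\sum_k\lambda_k2\sigma\bH_{\cD^k}$ with $2\sigma|\cD^k|=a$. Divide $[0,\frac12]$ into intervals of lengths $\lambda_k/2$. On the $k$-th interval, quickly open the family $\cD^k$ as in Lemma~\ref{lem:film}, hold it, and quickly close it again. Reflect this schedule about $s=\frac12$.

We obtain families $\cD(s)$, $s\in[0,1]$, with forces $f(s):=2\sigma\bH_{\cD(s)}$ of bounded total variation. If opening and closing are fast enough, they take total time at most $\eps$, and $\|\int_0^1f\dd s-F(t_0)\|_*\leq\eps/4$. By Lemma~\ref{lem:norm}~iii), we may fix $\delta$ such that $g:=\mathbb{P}e^{\delta^2\Delta}f$ satisfies $\|g-f\|_*\leq\eps/8$ for all $s$. With $\bar g:=\int_0^1g\dd s$, we get
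\begin{equation}\label{eq:cancel}
\|F(t_0)+g(s)-\bar g-f(s)\|_*\leq\eps/2.
\end{equation}

\step{2}{Averaging by inertia}
Let $Z(s)$ solve $Z''=g-\bar g$ with $Z(0)=Z'(0)=0$. By the symmetry of the schedule, $Z(1)=Z'(1)=0$. For $I=[t_1,t_1+\tau]$ put $s=(t-t_1)/\tau$, and let $\Phi_t$ be the time-one flow of the field $\tau^2Z(s)$. These maps preserve volume, and their velocity
\[
z:=\partial_t\Phi_t\circ\Phi_t^{-1}=\tau\int_0^1\big(\exp(\lambda\tau^2Z)\big)_*Z'\dd\lambda
\]
satisfies $z=O(\tau)$ and $\partial_tz=g-\bar g+O(\tau^2)$ in every $C^k$~norm.

\step{3}{The perturbed flow}
Let $X_t$ be the flow of $u$ with $X_{t_0}=\Id$, and put $\Psi_t:=X_t\circ\Phi_t$. Realize the schedule by a path $(\Omega_s,w_s)$ from $\Omega$ to $\Omega$, running the paths of Lemma~\ref{lem:film} forward and backward with $\mathcal{K}=\{\Psi_t:t\in I\}$. Set
\[
\tilde\Omega(t):=\Psi_t\Omega_s,\qquad\tilde u:=u+(X_t)_*z+\tau^{-1}(\Psi_t)_*w_s.
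\]
The transport equation holds exactly, and the pair equals $(\chi,u)$ at both ends of $I$. The added fields have mean zero. Indeed, a solenoidal field has mean zero if and only if its dual $(d-1)$-form is exact, and volume-preserving maps preserve this property.

Below, $o(1)$ denotes quantities which become uniformly small if we first take $\tau_0$ small and then, for given $I$, take the tolerance in Lemma~\ref{lem:film} small. Since $X_t$ and $\Psi_t$ tend to the identity in every $C^k$~norm as $\tau_0\to0$, we have
\begin{gather*}
\|\tilde u-u\|_{H^1}+\|\tilde\chi-\chi\|_{L^1}+\|\partial_t(\tilde u-u)-(g-\bar g)\|_{L^2}=o(1),\\
\|\sigma\bH_{\tilde\Omega(t)}-\sigma\bH_{\Omega(t)}-f\|_*=o(1),\qquad\tilde E-E=2\sigma|\cD(s)|+o(1).
\end{gather*}
The changes in the viscous and convective terms are divergences of symmetric tensors which are $o(1)$ in $L^1$. Thus $\tilde F=F(t_0)+g-\bar g-f+o(1)$ in $\|\cdot\|_*$, and~\eqref{eq:cancel} concludes the proof. \qed

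\section{Global continuation: Proof of Proposition~\ref{prop:cont}}\label{sec:cont}

We regularize the equation in a way which respects the energy, as in~\cite{Ab}. There are two additions. A small stress keeps the strain integrable, and the resolution is refined before the interface develops unresolved structure.

\step{1}{Preparation}
Choose $T'<t_1<t_2<T$ in one interval of regularity. On $[t_1,t_2]$, add $\frac{t-t_1}{t_2-t_1}(M_N-1)u(t_2)$ to the velocity, and transport $\Omega(t_1)$ by the new field. For large $N$, the result is a subsolution up to time $t_2$ with margin $\omega/2$. We may thus assume that $u(t_2)$ is a trigonometric polynomial.

Put $s_0:=S(t_2)>0$. It suffices to continue the pair as a piecewise regular flow with $S\geq s_0$ and $\|F\|_*\leq s_0/4$. Fix $b,\theta\in(0,1)$, to be chosen in terms of $s_0$ and $E_0$ only.

\step{2}{The scheme}
Suppose the flow has been constructed up to a time $t_j$, and $u(t_j)$ is a trigonometric polynomial. Choose $N=N_j$ large, with $M_{N/4}u(t_j)=u(t_j)$, and write $M=M_N$. Let $\mathcal{V}$ be the finite-dimensional space of solenoidal trigonometric polynomials with frequencies in $B_{2N}$.

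Let $|\cdot|_2$ be the Frobenius norm. Choose an even integer $q$ so large that $\Gamma(u):=(1+\int|\Ds u|_2^q\dd x)^{1/q}\geq\frac12\|\Ds u\|_{L^\infty}$ on $\mathcal{V}$. The stress $G(u):=\Gamma(u)^{1-q}|\Ds u|_2^{q-2}\Ds u$ satisfies
\[
\|G(u)\|_{L^1}\leq1,\qquad\int G(u):\Ds u\dd x\geq\Gamma(u)-1\geq\big(\tfrac12\|\Ds u\|_{L^\infty}-1\big)_+.
\]
For $t\geq t_j$ we solve
\begin{equation}\label{eq:scheme}
\partial_tu-\mu\Delta u=\mathbb{P}Mf,\qquad f:=\sigma\bH_{\Omega(t)}-\nabla\cdot(u\otimes u)+b\nabla\cdot G(u),
\end{equation}
where $\Omega(t)=X_t\Omega(t_j)$ and $X_t$ is the flow of $u$ from time $t_j$. This is an ordinary differential equation for $(u,X)$ in $\mathcal{V}\times C^1$, with a smooth right-hand side as long as $X$ is a diffeomorphism.

Test~\eqref{eq:scheme} with $M^{-1}u$. Since $\frac{\mathrm{d}}{\mathrm{d}t}\Per(\Omega(t))=-\langle\bH_{\Omega(t)},u\rangle$, $M^{-1}\geq1$ on $\mathcal{V}$, and $Mu(t_j)=u(t_j)$, we obtain
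\begin{equation}\label{eq:gain}
S(t)\geq S(t_j)+b\int_{t_j}^t\big(\tfrac12\|\Ds u\|_{L^\infty}-1\big)_+\dd s.
\end{equation}
In particular, $u$ stays bounded in $\mathcal{V}$, so the solution is global and smooth. Define $t_{j+1}$ by
\[
\int_{t_j}^{t_{j+1}}\big(1+\|\Ds u\|_{L^\infty}\big)\dd t=\theta,
\]
and repeat. Summing~\eqref{eq:gain} gives $(j-2)\theta\leq3(t_j-t_2)+2E_0/b$. Hence $t_j\to\infty$.

\step{3}{The unresolved curvature force}
On $[t_j,t_{j+1}]$, both $\nabla X_t$ and its inverse are bounded by $e^\theta$, since only the strain changes lengths. Second derivatives of $u$ are combinations of first derivatives of $\Ds u$. Bernstein's inequality thus gives $\|\nabla^2u\|_{L^\infty}\leq CN\|\Ds u\|_{L^\infty}$, and so $|\nabla^2X_t|\leq CN\theta$.

Let $C_j$ denote constants depending only on $\Omega(t_j)$ and the data. The pieces of $\partial\Omega(t)$ have curvature at most $C_j+CN\theta$, total area at most $E_0/\sigma$, and boundaries of measure at most $C_j$. By Lemma~\ref{lem:norm}~iii),
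\[
\sigma\|(1-M)\bH_{\Omega(t)}\|_*\leq CE_0\theta+C_j/N.
\]

\step{4}{The unresolved convective term}
Put $u^l:=M_{N/4}u$ and $u^h:=u-u^l$. Then $u^h(t_j)=0$, and $M$ leaves $u^l\otimes u^l$ unchanged. Since $\|f\|_*\leq C(E_0+1)$, equation~\eqref{eq:scheme} gives
\[
\frac12\frac{\mathrm{d}}{\mathrm{d}t}\|u^h\|_{L^2}^2\leq\langle f,M(1-M_{N/4})^2u\rangle\leq C(E_0+1)\|\Ds u\|_{L^\infty}.
\]
Therefore $\|(1-M)\nabla\cdot(u\otimes u)\|_*\leq C\|u\|_{L^2}\|u^h\|_{L^2}\leq C(E_0+1)\theta^{1/2}$.

\step{5}{Conclusion}
Up to a gradient,
\[
F=(M-1)\big(\sigma\bH_{\Omega(t)}-\nabla\cdot(u\otimes u)\big)+bM\nabla\cdot G(u).
\]
So $\|F\|_*\leq C(E_0+1)\theta^{1/2}+Cb+C_j/N_j$. Fix $b$ and $\theta$ small, and choose $N_j$ large at each step. Then $\|F\|_*\leq s_0/4$, while $S\geq s_0$ by~\eqref{eq:gain}. \qed

\section{Opening a neck: Proof of Proposition~\ref{prop:neck}}\label{sec:neck}

Let the two balls be centered at $\pm Re_d$, so that $x_0=0$. Put $r=r(t):=Vt$. We choose a small $\kappa>0$, then a large $V$, and then a field $W$ from Lemma~\ref{lem:cap}~ii) with $\|W\|_{H^1}\leq V^{-2}$. Constants $C$ depend only on $\mu$, $\sigma$ and $\Omega_0$, and constants $C_\kappa$ also on $\kappa$. The symbols $O$ and $o$ refer to $t\to0$ and may depend on all parameters.

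\step{1}{Sweeping out the gap}
Write $a=|x'|^{d-1}$ and $\alpha=a/r^{d-1}$. Near the origin, the gap between the balls is $\{|x_d|\leq g(a)\}$, where $g(a)=R-(R^2-a^{2/(d-1)})^{1/2}$ is smooth up to $a=0$. Let $w:=VW(x/r)$.

With $\varphi$ from~\eqref{eq:rim}, let $\Theta$ solve $(\alpha-\varphi)\Theta'=\Theta$ on $(1,\infty)$ with $\Theta(2)=2$. Then $\Theta(\alpha)=\alpha$ beyond the support of $\varphi$, and $\Theta(\alpha)=c(\alpha-1)$ near $\alpha=1$. So $\Theta$ is a smooth diffeomorphism from $[1,\infty)$ onto $[0,\infty)$. Where~\eqref{eq:rim} holds, the trajectories of $w$ satisfy
\[
\dot\alpha=\frac{d-1}t(\varphi-\alpha),\qquad\dot x_d=-\frac{d-1}t\varphi'x_d.
\]
Since $(\alpha-\varphi)\Theta''=\varphi'\Theta'$, they conserve $r^{d-1}\Theta(\alpha)$ and $x_d/\Theta'(\alpha)$.

Define $\hat\Omega(t)$ to agree with $\Omega_0$ outside the cylinder $\{|x'|\leq2r,\ |x_d|\leq r\}$. Inside the cylinder, let its complement be
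\[
\{|x'|\geq r,\ |x_d|\leq h(x',t)\},\qquad h:=g\big(r^{d-1}\Theta(\alpha)\big)\Theta'(\alpha).
\]
We have $\nabla^kh=O(r^{2-k})$ for $k\leq2$. For small $t$ the new gap therefore lies in the slab where~\eqref{eq:rim} holds, and $\hat\Omega(t)$ is transported by $w$. It is a regular set containing $B_r$. The two spheres have become two smooth hypersurfaces with common boundary $\partial D_r$, and for $\gamma>d-1$
\begin{equation}\label{eq:hat}
\Per(\hat\Omega)=\Per(\Omega_0)-2|D_r|+O(r^{d+1}),\qquad\int_{\partial\hat\Omega}|x|^{-\gamma}\dd\mathcal{H}^{d-1}\leq C_\gamma r^{d-1-\gamma}.
\end{equation}

\step{2}{The flow driven by the rim}
The two sheets pull on the rim with a force close to $f(t):=-2\sigma\bH_{D_{r(t)}}$. Let
\[
v(t):=\int_0^te^{(\mu(t-s)+\kappa^2r(s)^2)\Delta}\,\mathbb{P}f(s)\dd s,\qquad\text{so that}\quad\partial_tv-\mu\Delta v=\mathbb{P}e^{\kappa^2r^2\Delta}f.
\]
The force $f(s)$ is the divergence of a measure of mass $Cr(s)^{d-1}$ supported in $\overline{B_{r(s)}}$. For $\theta\leq1$, the kernel of $\nabla^{k+1}e^{\theta\Delta}\mathbb{P}$ obeys the Oseen bound $C(|x|+\sqrt\theta)^{-d-k-1}$. Hence
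\begin{equation}\label{eq:v}
|\nabla^kv(x,t)|\leq C_\kappa\int_0^t\frac{r(s)^{d-1}\dd s}{(|x|+r(s)+\sqrt{t-s})^{d+k+1}}\leq\frac{C_\kappa r^{d-1}}{(|x|+r)^{d+k-1}},
\end{equation}
with constants depending on $k$. To see the second inequality, use $r(s)\geq r/2$ for $s>t/2$. For $s<t/2$, use $t-s\geq t/2$ and $\sqrt t\geq r$, which holds for small $t$.

In particular $|v|\leq C_\kappa$. For large $V$, particles thus move by at most $r(t)/8$ up to time $t$. The flow $Y_t$ of $v$ from time zero is therefore a smooth volume-preserving embedding of $\{|x|>r/2\}$. By~\eqref{eq:v} and Gronwall's lemma,
\begin{equation}\label{eq:Y}
|\nabla^k(Y_t-\Id)(x)|\leq C_\kappa V^{-1}r^d|x|^{1-d-k}\quad\text{for }|x|>r/2,\ k\leq2.
\end{equation}
We define
\[
\Omega(t):=\T^d\setminus Y_t\big(\T^d\setminus\hat\Omega(t)\big),\qquad u:=v+\tilde w,\qquad\tilde w:=(Y_t)_*w.
\]
This is a regular flow for small $t>0$, and $B_{r/2}\subset\Omega(t)$.

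\step{3}{The surplus}
By~\eqref{eq:v}, \eqref{eq:Y} and the choice of $W$,
\[
\|u\|_{L^2}^2=O(r^d|\log r|),\qquad\|\nabla v\|_{L^2}^2\leq C_\kappa r^{d-2},\qquad\|\nabla\tilde w\|_{L^2}^2\leq CV^{-2}r^{d-2}.
\]
So the initial data are attained, and the dissipation up to time $t$ is at most $C_\kappa V^{-1}r^{d-1}$. By~\eqref{eq:hat} and~\eqref{eq:Y}, the map $Y_t$ changes the perimeter by at most $C_\kappa V^{-1}r^{d-1}$. Hence
\begin{equation}\label{eq:Sneck}
S(t)\geq\big(2\sigma|D_1|-C_\kappa V^{-1}-o(1)\big)r^{d-1}.
\end{equation}

\step{4}{The curvature force}
Put $c_0:=(d-1)/R$ and
\[
Q:=\bH_{\Omega(t)}-c_0\nabla\chi+2\bH_{D_r}.
\]
We claim that $\|Q\|_*\leq(C_\kappa V^{-1/2}+o(1))r^{d-1}$. By~\eqref{eq:Y}, each of the other balls contributes a measure with mean zero and mass $O(r^d)$. The remaining part of $Q$ is supported in $B_{1/3}$ and annihilates rigid motions. We may therefore test it with the field $\bar\eta$ of Lemma~\ref{lem:norm}~i). It consists of a surface part and a rim part.

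The density of the surface part is the deviation of the mean curvature from $c_0$. At the point $Y_t(x)$, it is at most
\[
O(1)\mathbf{1}_{\{|x|\leq3r\}}+C_\kappa V^{-1}r^d|x|^{-d-1}.
\]
By~\eqref{eq:hat} with $\gamma=d-\frac12$, its pairing with $\bar\eta$ is at most $O(r^d)+C_\kappa V^{-1}r^{d-1}$.

The rim part is the sum of the two inner conormals along $Y_t(\partial D_r)$, minus $2x'/|x'|$ along $\partial D_r$. Corresponding points are at distance at most $C_\kappa r/V$. The directions and length elements differ by $C_\kappa V^{-1}+O(r)$. By the H\"older bound for $\bar\eta$, the pairing is at most $C_\kappa V^{-1/2}r^{d-1}+O(r^d)$. This proves the claim.

\step{5}{The residual}
Up to a gradient,
\[
F=(e^{\kappa^2r^2\Delta}f-f)-\sigma Q+\partial_t\tilde w-\mu\Delta\tilde w+\nabla\cdot(u\otimes u).
\]
We estimate each term in $\|\cdot\|_*$. The first is at most $C\kappa r|f|\leq C\kappa r^{d-1}$. The field $\partial_t\tilde w$ is $O(1/r)$, has mean zero and is supported in $B_{3r}$, so it contributes $O(r^{d-1/2})$ by Lemma~\ref{lem:norm}~i). The viscous term contributes at most $C\|\nabla\tilde w\|_{L^1}\leq CV^{-1}r^{d-1}$, and the convective term is $o(r^{d-1})$. Altogether,
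\[
\|F(t)\|_*\leq\big(C\kappa+C_\kappa V^{-1/2}+o(1)\big)r^{d-1}.
\]
Choose $\kappa$ small and then $V$ large. By~\eqref{eq:Sneck}, the pair is a subsolution with margin $\sigma|D_r|$ for small times. \qed

\begin{proof}[Proof of Corollary~\ref{cor:wall}]
Reflecting the drop in $\{x_d=0\}$ gives two touching balls in $\T^d$. The subsolution above is symmetric under this reflection, and the scheme of Section~\ref{sec:cont} preserves the symmetry.

In Lemma~\ref{lem:HB}, a symmetric $F$ can be approximated using symmetric families. Indeed, one symmetrizes $\eta$, takes $x_*$ in the open channel, places half of the area there, and reflects. The proof of Lemma~\ref{lem:film} is carried out in the open channel, which contains both phases, and then reflected. Thus the solutions of Theorem~\ref{thm:balls}~ii) can be taken symmetric.

For such a solution, $u$ is tangent to the walls and $|\nabla\chi|$ does not charge them. A tangential solenoidal test field on the channel extends by reflection to a solenoidal Lipschitz field, which is admissible after mollification. So the restriction to the channel is a BV~solution with energy equality.
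\end{proof}

\section{A borderline vortex: Proof of Proposition~\ref{prop:vortex}}\label{sec:vortex}

We construct a flow supported in $B_{1/8}$ with datum $U$, and place one copy of it, with the appropriate sign, at each of the points $\pm\frac14e_2$. The interface then stays at rest and exerts no force. All fields below are swirls $x^\perp f(|x|)$, so the convective term is a gradient. Again write $L=\log(1/t)$.

\step{1}{The heat flow}
Let $\zeta\in C_c^\infty(B_{1/8})$ be radial and equal to one on $B_{1/10}$, and put $\bar v:=\zeta e^{\mu t\Delta}U$. Then $(\partial_t-\mu\Delta)\bar v=O(e^{-c/t})$. By~\eqref{eq:dom} and dominated convergence,
\[
L^\beta\sqrt t\,\bar v(\sqrt t\,y,t)\to2^\beta A\,U_*(y),\qquad U_*(y):=\frac{y^\perp}{|y|^2}\big(1-e^{-|y|^2/4\mu}\big),
\]
locally uniformly as $t\to0$. The Lamb--Oseen profile $U_*$ satisfies
\[
-2\mu\Delta U_*=U_*+y\cdot\nabla U_*=\frac{y^\perp}{2\mu}e^{-|y|^2/4\mu}.
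\]

\step{2}{Braking the core}
Choose $f\in C_c^\infty(0,\infty)$ with
\[
\int_{\R^2}|y|^2f(|y|)\dd y=0,\qquad c_1:=\frac1{2\mu}\int_{\R^2}|y|^2f(|y|)e^{-|y|^2/4\mu}\dd y>0.
\]
Put $Q(y):=y^\perp f(|y|)$ and $Q_1:=-\frac12(Q+y\cdot\nabla Q)-\mu\Delta Q$. Both fields are orthogonal to rigid motions. Integrating by parts gives $\langle Q_1,U_*\rangle=c_1$. Define
\[
u_\lambda:=\bar v-\lambda L^{-\beta}t^{-1/2}Q(x/\sqrt t).
\]
Then $u_\lambda(t)\to U$ in $L^2$ as $t\to0$, and the formula for $\|u_\lambda-u_{\lambda'}\|_{L^2}$ holds. Up to a gradient,
\[
F=-\lambda L^{-\beta}t^{-3/2}\big(Q_1+\beta L^{-1}Q\big)(x/\sqrt t)+O(e^{-c/t}).
\]
Lemma~\ref{lem:norm}~i) with $r=\sqrt t$ gives $\|F\|_*\leq C_1\lambda L^{-\beta}$ for small $t$, where $C_1$ depends only on $\mu$ and $f$.

\step{3}{The surplus}
With $c_2:=\langle Q_1,Q\rangle$ we have
\[
S'=-\langle F,u_\lambda\rangle=\frac{\lambda}{tL^{2\beta}}\big(2^\beta Ac_1-\lambda c_2+o(1)\big).
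\]
Since $\frac12<\beta\leq1$, integration gives $S(t)\geq\lambda Ac_1L^{1-2\beta}$ for small $\lambda$ and small $t$. If $\beta<1$, this exceeds $3C_1\lambda L^{-\beta}$ for small $t$. If $\beta=1$, it does so as soon as $A>3C_1/c_1$. In both cases we obtain a subsolution with margin $C_1\lambda L^{-\beta}$. \qed

\end{document}
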